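\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering,margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ec}{\check{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}

\begin{document}

\title[A uniform proportion of non-vanishing]{A uniform proportion of non-vanishing \\ for Hecke $L$-functions of every order}
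\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field containing the $r$-th roots of unity, let $\psi$ be a unitary Hecke character of $K$, and let $\chi_q$ be the $r$-th power residue character. We prove that $L(1/2,\psi\chi_q)\neq 0$ for at least $1/5$ of the squarefree $q$ if $r\geq 4$, and for at least $1/6$ if $r=3$. The proportions previously known tend to zero as $r$ grows. It follows that at least $20\%$ of the curves $y^2=x^3-qx$ with $q\in\Z[i]$ squarefree have rank $0$ over $\Q(i)$. The proof uses neither a large sieve nor the continuation of Kubota's Dirichlet series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Twisting a Hecke character by characters of a fixed order $r\geq 3$ gives a family of $L$-functions with unitary symmetry. By the conjectures of Katz and Sarnak \cite{KS}, almost all of its central values should be non-zero. Castillo, de Faveri, and Dunn \cite{CFD} proved that a positive, unspecified proportion are non-zero when $r=4$ and the base field is $\Q(i)$, and deduced that a positive proportion of quartic twists of the congruent number curve have rank $0$. Diaconu, Ion, Pa\c{s}ol, and Popa \cite{DIPP} then treated residue symbols of every order. For $r\geq 4$ their proportion is $\frac{1}{4r+2}$.

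We show that this decay in $r$ can be removed. Here is an arithmetic consequence.

\begin{theorem}[Rank $0$ for one fifth of the twists]\label{thm:elliptic}
Order $q$ by norm. The curve $y^2=x^3-qx$ has rank $0$ over $\Q(i)$ for a set of squarefree $q\in\Z[i]$ of relative lower density at least $\frac15$. The same holds for $y^2=x^3+q$ over $\Q(\zeta_3)$ and squarefree $q\in\Z[\zeta_3]$.
\end{theorem}

Let $K$ be a number field containing the group $\mu_r$ of $r$-th roots of unity, which we identify with a subgroup of $\mathbb{C}^\times$. For $q\in K^\times$, let $\chi_q$ be the primitive Hecke character with $\chi_q(\mathfrak p)=\big(\frac{q}{\mathfrak p}\big)_r$ at almost all primes. The $L$-function of each curve above is $L(s,\psi\chi_q)L(s,\overline{\psi\chi_q})$, with $r=4$ or $6$ and a fixed $\psi$ \cite[Chapter 18]{IR}. By the theorem of Coates and Wiles \cite{CW}, the rank is $0$ if $L(1/2,\psi\chi_q)\neq0$. So Theorem~\ref{thm:elliptic} follows from our main result.

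\begin{theorem}[Uniform proportion of non-vanishing]\label{thm:main}
Let $r\geq3$, let $K\supset\mu_r$ be a number field, and let $\psi$ be a unitary Hecke character of $K$. Fix a bounded Jordan measurable set $\Omega\subset K\otimes\R$ of positive measure, and a residue class $a \bmod \mathfrak m$ of $\cO_K$ that contains a squarefree element. Let $\mathcal F(T)$ be the set of squarefree $q\in\cO_K\cap T\Omega$ in this class. Then
\[
\liminf_{T\to\infty}\frac{\#\{q\in\mathcal F(T): L(1/2,\psi\chi_q)\neq0\}}{\#\mathcal F(T)}\geq
\begin{cases} 1/6 & \text{if } r=3,\\ 1/5 & \text{if } r\geq4.\end{cases}
\]
\end{theorem}

Taking $K=\Q(i)$, $r=4$, and $q\equiv1 \bmod (1+i)^7$ shows that \cite[Theorem 1.2]{CFD} holds with any constant $c<\frac15$, for every frequency.

\begin{remark}
The theorem is unconditional, but it falls short of the conjectured proportion $1$. Our mollifier has length at most $X^{1/4}$, where $X$ is the size of the conductor. Section~\ref{sec:overview} explains why the argument stops there.
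\end{remark}

\subsection{Related works}

The method of mollified moments for fixed order characters goes back to Soundararajan \cite{Sou}, who obtained the proportion $\frac78$ for quadratic Dirichlet characters. David, de Faveri, Dunn, and Stucky \cite{DDDS} obtained $14\%$ for cubic characters over $\Q(\zeta_3)$. The results of \cite{DIPP} concern trivial $\psi$, fields containing $\mu_{2r}$, and squarefree ideals ordered by norm. They give $\frac1{12}$ for $r=3$, $\frac1{18}$ for $r=4$, $\frac1{22}$ for $r=5$, and so on. Under GRH, one-level densities gave $\frac2{13}$ in the cubic family \cite{DG} and $5\%$ in a quartic family \cite{GZ}. The proportions in Theorem~\ref{thm:main} exceed all of these values for $r \geq 3$.

Moments weighted by correction polynomials were studied by Friedberg, Hoffstein, and Lieman \cite{FHL} and by Diaconu \cite{Dia}. Our weights for non-squarefree $q$ are those that arise from Diaconu's Rankin--Selberg convolution of metaplectic Eisenstein series, although we derive them directly.

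Mean values of sums of Gauss sums were bounded in \cite{DDDS} by means of the cubic large sieve. Rankin--Selberg theory was brought to bear on the higher order large sieve of \cite{BGL} by de Faveri, Dunn, and Hoffstein \cite{FDH}; see also \cite{dF}. Our mean value estimate adapts a classical argument, which bounds Fourier coefficients by Parseval's identity and a count of how often a horocycle covers the quotient \cite[Lemma 2.10 and Theorem 3.2]{Iwa}.

\subsection{Results on moments}\label{sec:moments}

Let $S$ be a finite set of places containing the infinite places, the places ramified in $K$ or for $\psi$, and those dividing $r\mathfrak m$. Assume that the ring $\cO$ of $S$-integers is principal. It is a lattice in $K_S:=\prod_{v\in S}K_v$, and the module $|x|$ of $K_S$ restricts to the ideal norm on $\cO$. Normalize Haar measure so that $K_S/\cO$ has volume $1$. For $t>0$, let $[t]\in K_S^\times$ have infinite components $t^{1/[K:\Q]}$ and finite components $1$. Thus $|[t]|=t$.

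Write $\big(\frac{\cdot}{\cdot}\big)$ for the $r$-th power residue symbol of $\cO$, extended by zero to pairs that are not coprime. For $0\ne q\in\cO$ and ideals $(n)$ of $\cO$, put
\[
\nu_q(n):=\psi((n))\leg{q}{n}\qquad\text{and}\qquad L_q(s):=\sum_{(n)}\frac{\nu_q(n)}{|n|^s}.
\]
Then $L_q(1/2)\neq0$ if and only if $L(1/2,\psi\chi_q)\neq0$.

The elements $q$ for which $\psi\chi_q$ is a power of the norm form at most one class in $K^\times/K^{\times r}$. Call the coset of $K_S^{\times r}$ containing them \emph{exceptional}. Fix $\Phi\in C_c^\infty(K_S^\times)$ with $0\leq\Phi\leq1$, supported in one non-exceptional coset of $K_S^{\times r}$. For large $X$, set
\[
\cS(\beta_q):=\sum_{q\in\cO}\beta_q\,\Phi\Big(\frac{q}{[X]}\Big)\qquad\text{and}\qquad\check\Phi(s):=\int_{K_S}\Phi(x)|x|^s\,dx.
\]

\begin{prop}\label{prop:first}
Let $m\in\cO$ be squarefree with $|m|\leq X^{1/4}$. Then
\[
\cS\big(L_q(\tfrac12)\nu_q(m)\big)=X\check\Phi(0)\sum_{\substack{(n)\\ (mn)\textnormal{ an $r$-th power}}}\frac{\psi((mn))}{|n|^{1/2}}\frac{\varphi(mn)}{|mn|}
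+O\Big(X^{\frac34+\ep}|m|^{\frac12}+\frac{X^{\frac{23}{24}+\ep}}{|m|^{1/2}}\Big).
\]
\end{prop}

In \eqref{eq:A} we define numbers $A(q)\geq|L_q(1/2)|^2$, with equality when $q$ is squarefree.

\begin{prop}\label{prop:second}
Let $m_1,m_2\in\cO$ be squarefree with $|m_i|\leq X$. Write $m_i=ba_i$, where $b=\gcd(m_1,m_2)$. Then
\[
\cS\big(A(q)\nu_q(m_1)\overline{\nu_q(m_2)}\big)=X\Res_{s=0}X^s\mathcal G_{m_1,m_2}(s)+O\big(X^\ep(\cR(m_1,m_2)+\cR(m_2,m_1))\big),
\]
where $\mathcal G_{m_1,m_2}$ is given in \eqref{eq:G} and
\[
\cR(m_1,m_2):=X^{\frac12}|m_1m_2|^{\frac12}+X^{\frac12+\frac1{2r}}|a_1|^{\frac12}+X^{\frac12+\frac1r}\frac{|a_2|^{\frac12-\frac1{2r}}}{|a_1|^{\frac12}}+\frac{X^{\frac{19}{20}}}{|a_1a_2|^{\frac9{20}}}.
\]
\end{prop}

The point is that the exponents of $m_1$ and $m_2$ stay bounded as $r$ grows. We prove these propositions in Sections~\ref{sec:first} and \ref{sec:second}, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:mollifier}.

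\section{Conventions}

Implied constants may depend on $K,r,\psi,S,\Phi$, and on $\ep>0$, whose value may change from line to line. A sum over $(n)$ runs over non-zero ideals of $\cO$, while a sum over $n$ runs over elements. The letter $p$ denotes a prime of $\cO$, taken up to units, and $P:=|p|$. We write $\zeta(s):=\prod_p(1-P^{-s})^{-1}$.

By the $S$-unit theorem, every $x\in K_S^\times$ has a multiple by $\cO^\times$ whose ratio to $[|x|]$ lies in a fixed compact subset of $K_S^\times$. Such elements are called \emph{balanced}. The letter $\fB$ denotes a sufficiently large fixed compact subset of $K_S$.

A function $V\in C_c^\infty(K_S^\times)$ is \emph{admissible} if it is supported in a fixed compact set and is invariant under a fixed compact open subgroup of the finite part of $K_S^\times$. We write $\|V\|$ for the supremum of its archimedean derivatives up to a sufficiently large fixed order.

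\section{Overview of the argument}\label{sec:overview}

Consider the second moment twisted by $\nu_q(m_1)\overline{\nu_q(m_2)}$, with $|m_i|\approx M$. Poisson summation in $q$ leaves an error term of the shape
\[
\frac{XM}{(C_1C_2)^{3/2}}\sum_{0<|k|\ll M^2}\Big(\sum_{\substack{|c_1|\approx C_1\\ m_1\mid c_1}}g(k,c_1)\Big)\overline{\Big(\sum_{\substack{|c_2|\approx C_2\\ m_2\mid c_2}}g(k,c_2)\Big)},\qquad C_1C_2\approx XM^2,
\]
where $g(k,c)$ is a Gauss sum of order $r$. The convexity bound for Kubota's Dirichlet series, applied to an inner sum, loses a power of $M$ that grows with $r$. We avoid this loss, and two others, as follows.

First, each inner sum is the $k$-th Fourier coefficient of an incomplete Eisenstein series of level $m_i$, whatever the value of $r$. Its $L^2$ norm can be bounded by unfolding. Parseval's identity then gives square-root cancellation on average over $k$, apart from a term that reflects Kubota's theta function. Without that term the error would be $X^{1/2}M$. After summing over the mollifier this allows $M<X^{1/4}$. To go further one would need cancellation between the two Eisenstein series, which Cauchy--Schwarz discards.

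Second, the theta term is too large when $r$ is small. It disappears if a single condition $\one_{p\mid c}$ is replaced by $\one_{p\mid c}-\frac1{P+1}$. (In the cubic case this local proportion is familiar from \cite{HBP}.) We produce exactly this replacement by inserting a suitable even Dirichlet polynomial into the approximate functional equation.

Third, we do not sieve to squarefree $q$. The weights $A(q)$ are non-negative and need no coprimality between $c_1$ and $c_2$. The $q$ that are not squarefree in $\cO$ have small density once $S$ is large.

\section{Preliminaries}

\subsection{Gauss sums and Poisson summation}

Let $\ec$ be the standard additive character of $K_S$, for which $\cO$ is self-dual, and put $\widehat f(\xi):=\int f(x)\ec(-\xi x)\,dx$. For $k,c\in\cO$ with $c\neq0$, define
\[
g(k,c):=\sum_{d\bmod c}\leg{d}{c}\ec\Big(\frac{kd}{c}\Big).
\]
Then $g(0,c)=\varphi(c)$ if $(c)$ is an $r$-th power, and $g(0,c)=0$ otherwise.

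\begin{lemma}\label{lem:PV}
Let $V$ be admissible, $x\in K_S^\times$, and $0\neq c\in\cO$. Then
\[
\sum_{q\in\cO}\leg{q}{c}V\Big(\frac qx\Big)=\frac{g(0,c)}{|c|}\,|x|\int V+O\big(\|V\|\,|c|^{1/2+\ep}\big).
\]
\end{lemma}

\begin{proof}
For every $x\in K_S^\times$ we have $\sum_{k\neq0}|\widehat V(kx)|\ll\|V\|/|x|$, as one sees after making $x$ balanced. So for a primitive character modulo $f$, the non-zero frequencies in Poisson summation contribute $O(\|V\|\,|f|^{1/2})$. M\"obius inversion reduces the lemma to this case.
\end{proof}

\subsection{Functional equations}

Suppose that $q/[X]$ lies in the support of $\Phi$. The component $\nu_S$ of the idele class character $\psi\chi_q$ on $K_S^\times$ does not depend on $q$. By reciprocity,
\begin{equation}\label{eq:recip}
\nu_q(n)=\leg{n}{q}\overline{\nu_S(n)}.
\end{equation}
Let $L_S(s)$ and $\epsilon_S(s)=\epsilon_S(\frac12)\Delta^{1/2-s}$ be the products of Tate's local factors of $\nu_S$. Put
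\[
G(s):=\Delta^{s/2}\frac{L_S(\frac12+s)}{L_S(\frac12)},\qquad \widetilde G(s):=\overline{G(\bar s)},\qquad D_q(s):=\sum_{(k)}\frac{g(k,q)\nu_S(k)}{|k|^s}.
\]
The function $G$ is holomorphic for $\Re s>-\frac12$ and decays exponentially on vertical lines.

\begin{lemma}\label{lem:FE}
There is a constant $\epsilon_0$ such that
\[
|q|^{s/2}G(s)L_q(\tfrac12+s)=\epsilon_0\overline{\nu_S(q)}\,|q|^{-(1+s)/2}\widetilde G(-s)D_q(\tfrac12-s).
\]
Both sides are entire and decay rapidly in vertical strips.
\end{lemma}

\begin{proof}
This is Hecke's functional equation for a possibly imprimitive character. For a Schwartz function $f$ on $K_S$, Poisson summation gives
\[
\sum_n\leg nq f(nx)=\frac1{|qx|}\sum_kg(k,q)\widehat f\Big(\frac k{qx}\Big).
\]
Integrate against $\nu_S(x)|x|^{1/2+s}$ over $K_S^\times/\cO^\times$ and apply the local functional equations, as in \cite{Tate}. The terms $n=0$ and $k=0$ contribute nothing, since $\psi\chi_q$ is not a power of the norm.
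\end{proof}

\subsection{The weights for the second moment}

For non-zero $c_1,c_2\in\cO$, define
\[
\rho(q;c_1,c_2):=\sum_{\substack{d_1\bmod c_1,\ d_2\bmod c_2\\ d_1c_2-d_2c_1\equiv q\bmod c_1c_2}}\leg{d_1}{c_1}\overline{\leg{d_2}{c_2}}.
\]
Two properties follow at once from the definition:
\begin{align}
\sum_{q\bmod c_1c_2}\rho(q;c_1,c_2)\ec\Big(\frac{kq}{c_1c_2}\Big)&=g(k,c_1)\overline{g(k,c_2)},\label{eq:rhoFT}\\
\rho(eq;c_1,c_2)&=\leg e{c_1}\overline{\leg e{c_2}}\rho(q;c_1,c_2)\qquad\text{if }(e,c_1c_2)=1.\label{eq:rhoe}
\end{align}

\begin{lemma}\label{lem:rho}
We have
\[
\rho(q;c_1,c_2)=\sigma(c_1,c_2)\prod_p\rho_p(q;v_p(c_1),v_p(c_2)),
\]
where $\sigma(c_1,c_2)\in\mu_r$ depends only on the classes of $c_1$ and $c_2$ in $K_S^\times/K_S^{\times r}$. With $v:=v_p(q)$, the local factors are $\rho_p(q;0,0)=1$ and otherwise
\[
\rho_p(q;i,j)=\begin{cases}
\varphi(p^i)&\text{if } 1\leq i=j<v,\\
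-P^{v-1}+\one_{r\mid v}\,\varphi(p^v)&\text{if } 1\leq i=j=v,\\
\varphi(p^v)\chi_q(p)^{i-j}&\text{if } i\neq j,\ \min(i,j)=v,\ r\mid v,\\
0&\text{in all remaining cases.}
\end{cases}
\]
The mean of $\rho_p(q;i,j)$ over $q$ has modulus at most $1$, and it vanishes unless $r\mid i$ and $r\mid j$.
\end{lemma}

\begin{proof}
The sum factors by the Chinese remainder theorem. Write $c_1=p^iu_1$ and $c_2=p^ju_2$ with $p\nmid u_1u_2$. After rescaling $d_1$ and $d_2$, the factor at $p$ is the product of $\big(\frac{(-1)^{ij+j}u_1^ju_2^{-i}}{p}\big)$ and
\begin{equation}\label{eq:rhop}
\rho_p(q;i,j):=\leg{-1}p^{ij+j}\sum_{\substack{d_1\bmod p^i,\ d_2\bmod p^j\\ d_1p^j-d_2p^i\equiv q\bmod p^{i+j}}}\leg{d_1}{p^i}\overline{\leg{d_2}{p^j}}.
\end{equation}
The first of these is the tame Hilbert symbol of $-c_1$ and $c_2$ at $p$. By Hilbert reciprocity, its product $\sigma$ over all $p$ has the stated property. The claim about the mean is clear from \eqref{eq:rhop}.

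Write $q=p^vq'$. If $i=j\geq1$, the congruence says that $v\geq i$ and $d_1\equiv d_2+q/p^i \bmod p^i$. For $v>i$ the sum is $\varphi(p^i)$. For $v=i$, the ratio $d_1/d_2$ takes each value other than $0$ and $1$ modulo $p$ exactly $P^{i-1}$ times. This gives the second case.

If $i>j$, then $d_1$ is a unit only when $v=j$, and then $d_1\equiv q'\bmod p$. The sum over $d_2$ is $\one_{r\mid v}\varphi(p^v)$. If $i<j$ the argument is the same, with $d_2\equiv-q'\bmod p$, and the sign is cancelled by the factor in front of \eqref{eq:rhop}.
\end{proof}

Put $y=y_p:=P^{-1/2-s}$, and define
\begin{equation}\label{eq:Rp}
R_p(s,q):=\sum_{i,j\geq0}\rho_p(q;i,j)\psi((p))^{i-j}y^{i+j},\qquad Z(s,q):=\zeta(1+2s)\prod_pR_p(s,q).
\end{equation}

\begin{lemma}\label{lem:Z}
The function $|q|^sG(s)\widetilde G(s)Z(s,q)$ is entire, even, and rapidly decaying in vertical strips. Moreover,
\begin{equation}\label{eq:A}
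A(q):=Z(0,q)\geq|L_q(\tfrac12)|^2,
\end{equation}
with equality if $q$ is squarefree.
\end{lemma}

\begin{proof}
Let $v=v_p(q)$. When $r\mid v$, let $\eta$ be the value of $\psi\chi_q$ at $p$. Summing the values in Lemma~\ref{lem:rho}, we find that the Euler factor of $Z(s,q)$ is
\[
\frac{R_p(s,q)}{1-y^2}=\sum_{0\leq i<v}P^{-2is}+\one_{r\mid v}\,\frac{\varphi(p^v)}{P^v}\cdot\frac{P^{-2vs}}{(1-\eta y)(1-\bar\eta y)}.
\]
For $v=0$ this is the Euler factor of $L(\frac12+s,\psi\chi_q)L(\frac12+s,\overline{\psi\chi_q})$. For $v\geq1$ its value at $s=0$ is at least $v$, and it is identically $1$ if $v=1$. This proves \eqref{eq:A}.

Let $Q_p(s)$ be the quotient of this factor by the Euler factor of that product of primitive $L$-functions. If $r\nmid v$, then $p$ divides the conductor exactly once, and $P^{(v-1)s}Q_p(s)$ is visibly even. If $r\mid v$ and $v>0$, then $p$ does not divide the conductor, and
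\[
Q_p(s)=\sum_{i=0}^vP^{-2is}+\frac1P\sum_{i=1}^{v-1}P^{-2is}-\frac{\eta+\bar\eta}{\sqrt P}\sum_{i=0}^{v-1}P^{-(2i+1)s}.
\]
So $P^{vs}Q_p(s)$ is even. The first assertion now follows from the functional equations of the primitive $L$-functions.
\end{proof}

\subsection{The metaplectic cover}

Let $\bG:=\SL_2(K_S)$, and let $U$ be the group of matrices $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. At each place, let $\mathrm x(g)$ be the lower left entry of $g$ if it is non-zero, and the lower right entry otherwise. Kubota's cover $\widetilde\bG$ is the set $\bG\times\mu_r$ with the product
\[
(g,\xi)(g',\xi')=(gg',\xi\xi'\beta(g,g')),\qquad\beta(g,g'):=\Big(\frac{\mathrm x(gg')}{\mathrm x(g)},\frac{\mathrm x(gg')}{\mathrm x(g')}\Big)_S.
\]
Here $(\cdot,\cdot)_S$ is the product of the $r$-th order Hilbert symbols at the places in $S$. The infinite places are complex and contribute nothing. Also $\beta(g,g')=1$ if $g$ or $g'$ lies in $U(K_S)$.

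We use Kubota's theorem \cite{Kub} in the following form; see also \cite[\S0.1--0.2]{KP}. For the appropriate normalization of the Hilbert symbol, the map $\gamma\mapsto\tilde\gamma:=(\gamma,\kappa(\gamma))$ is a homomorphism $\SL_2(\cO)\to\widetilde\bG$. Here $\kappa(\gamma)=\big(\frac dc\big)$ if the bottom row $(c,d)$ of $\gamma$ has $c\neq0$, and $\kappa(\gamma)=1$ if $c=0$. All other elements $g\in\bG$ are lifted to $(g,1)$.

\section{Twisted sums of Gauss sums}

For a prime $p$, put
\[
\delta_p(c):=\one_{p\mid c}\qquad\text{and}\qquad\delta_p^\circ(c):=\one_{p\mid c}-\frac1{P+1}.
\]

\begin{prop}[Mean square in the level aspect]\label{prop:key}
Let $\ell,e\in\cO$ be coprime and squarefree, with $e$ balanced. Let $w=\prod_{p\mid\ell}w_p$, where each $w_p$ is $\delta_p$ or $\delta_p^\circ$. Let $C,N>0$, and define $R>0$ by $R^2=C^2|e|/N$. For admissible $V$ we have
\[
\sum_{k\in\cO\cap[N]\fB}\Big|\sum_{c\in\cO}w(c)\leg ec g(k,c)V\Big(\frac c{[C]}\Big)\Big|^2\ll\|V\|^2(2+R)^\ep\,C^2\Big(|e|+\frac N{|\ell|}\Big)(1+u),
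\]
where $u=0$ if some $w_p$ is $\delta_p^\circ$, and $u=R^{2/r}/|\ell e|$ otherwise.
\end{prop}

\begin{proof}
\emph{Step 1: an incomplete Eisenstein series.}
Fix a non-negative $h\in C_c^\infty(K_S)$ with integral $1$ and sufficiently small support around $0$. If $g\in\bG$ has bottom row $(c,d)$, put
\[
F(g,\xi):=\xi\,V\Big(\frac c{[R]}\Big)h\Big(\frac dc\Big).
\]
This function is left invariant under $U(K_S)$. It vanishes unless $(c,d)\in[R]\mathcal K$, for a fixed compact $\mathcal K\subset K_S^\times\times K_S$. It is right invariant under a fixed compact open subgroup at the finite places, because $\beta(g,g')=1$ when $\mathrm x(gg')/\mathrm x(g)$ is close to $1$.

Right archimedean derivatives commute with scaling of the bottom row. So each such derivative $DF$ of bounded order has the form $\xi f_D((c,d)/[R])$, where $f_D$ is supported in $\mathcal K$ and has derivatives $O(\|V\|)$.

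For squarefree $L$, let $\Gamma_0(L)\subset\SL_2(\cO)$ be defined by $L\mid c$, and put
\[
E_L(g):=\sum_{\gamma\in U(\cO)\backslash\Gamma_0(L)}F(\tilde\gamma g).
\]
Expand $w(c)=\sum_{(\ell')\mid(\ell)}\lambda_{\ell'}\one_{\ell'\mid c}$ and set $E_w:=\sum\lambda_{\ell'}E_{\ell'e}$. Choose $\gamma_0\in\SL_2(\cO)$ congruent to the identity modulo $\ell$ and to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo $e$. Then $E(g):=E_w(\tilde\gamma_0g)$ is a sum over coprime rows $(c,d)$ with $e\mid d$, weighted by $w(c)$. It is invariant under the lift of
\[
\Gamma:=\gamma_0^{-1}\Gamma_0(\ell e)\gamma_0=\Big\{\begin{pmatrix}*&b\\c&*\end{pmatrix}\in\SL_2(\cO):\ \ell\mid c,\ e\mid b\Big\}.
\]

Let $\tau:=[R/C]$ and $a:=\operatorname{diag}(\tau,\tau^{-1})$, so that $|\tau|^2=|e|/N$. Then
\[
E(n(x)a)=\sum_{c}w(c)V\Big(\frac c{[C]}\Big)\sum_{d\equiv0\bmod e}\leg dc h\Big(\frac{x+d/c}{\tau^2}\Big).
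\]
This is a function on $K_S/e\cO$, and its Fourier coefficient at $k/e$ is
\[
\frac1N\,\widehat h\Big(\frac{k\tau^2}e\Big)\sum_cw(c)\leg ec g(k,c)V\Big(\frac c{[C]}\Big).
\]
For $k\in[N]\fB$, the argument of $\widehat h$ lies in a fixed compact set, on which $|\widehat h|\geq\frac12$ by the choice of $h$. Write $\Sigma$ for the sum to be estimated. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\Sigma\ll\frac{N^2}{|e|}\int_{K_S/e\cO}|E(n(x)a)|^2\,dx.
\end{equation}

\emph{Step 2: from the horocycle to the quotient.}
Sobolev's inequality gives
\[
|E(g)|^2\ll\sum_D\int_{\mathcal U}|DE(gg')|^2\,dg',
\]
for a fixed compact neighborhood $\mathcal U$ of the identity in $\bG$ and finitely many archimedean derivatives $D$. Each $|DE|$ is a function on $\Gamma\backslash\bG$. So the integral in \eqref{eq:parseval} is
\[
\ll\sum_D\int_{\Gamma\backslash\bG}|DE(g)|^2J(g)\,dg,\qquad J(g):=\sum_{\gamma\in U(e\cO)\backslash\Gamma}\int_{K_S}\one_{\mathcal U}(a^{-1}n(-x)\gamma g)\,dx.
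\]
Each integral in $J(g)$ is $O(|\tau|^2)$. It vanishes unless $\tau(0,1)\gamma g$ lies in the compact set $\mathcal K':=(0,1)\mathcal U$. A coset is determined by its bottom row. We therefore need to count the primitive vectors in $\mathcal K'$ of the $\cO$-lattice $\Lambda:=\tau(\ell\cO\oplus\cO)g$, whose covolume is $|\ell||\tau|^2$.

If these vectors are all proportional, they differ by units in a fixed compact subset of $K_S^\times$, and there are $O(1)$ of them. If two are independent, then $\Lambda$ has a fundamental domain inside a fixed compact set, and there are $O(1/(|\ell||\tau|^2))$ of them. Hence $J(g)\ll|\tau|^2+1/|\ell|$, and
\begin{equation}\label{eq:toL2}
\Sigma\ll\frac{N}{|e|}\Big(|e|+\frac N{|\ell|}\Big)\max_D\|DE_w\|^2,
\end{equation}
where the norm is that of $L^2(\Gamma_0(L)\backslash\bG)$ with $L:=\ell e$. It remains to show that
\begin{equation}\label{eq:L2}
\|DE_w\|^2\ll\|V\|^2(2+R)^\ep R^2(1+u).
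\end{equation}
We only use properties that $DF$ shares with $F$. So we omit $D$, and we assume $\|V\|=1$.

\emph{Step 3: unfolding.}
Let $\omega_c:=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. The Bruhat decomposition shows that
\[
\int_{K_S/\cO}E_L(n(x)g)\,dx=\sum_{\eta\in\cO^\times}F(\operatorname{diag}(\eta^{-1},\eta)g)+\sum_{\substack{c\neq0\\L\mid c}}g(0,c)\int_{K_S}F(\omega_cn(x)g)\,dx.
\]
Identify $U(K_S)\backslash\bG$ with the space of bottom rows, with Lebesgue measure. The support of $F$ has measure $O(R^2)$, and at each of its points only $O(1)$ units contribute. Unfolding one factor gives
\begin{equation}\label{eq:unfold}
\|E_L\|^2=O(R^2)+\sum_{c\neq0}\one_{L\mid c}\frac{g(0,c)}{|c|}\Psi(c),
\end{equation}
where
\[
\Psi(c):=|c|\int_{U(K_S)\backslash\bG}\overline{F(g)}\int_{K_S}F(\omega_cn(x)g)\,dx\,dg.
\]

Let $\mathbf v'$ and $\mathbf v$ be the top and bottom rows of $g$. The integrand vanishes unless both $\mathbf v$ and $c\mathbf v'+cx\mathbf v$ lie in $[R]\mathcal K$. These two vectors have determinant $\pm c$, so $c\in[R^2]\fB$. Also $cx$ is confined to a set of bounded measure. Hence $\Psi(c)\ll R^2$.

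Only those $c$ with $(c)=(j)^r$ and $L\mid j$ contribute to \eqref{eq:unfold}. There are $O(R^{2/r}/|L|)$ such ideals, each with $O((2+R)^\ep)$ generators in $[R^2]\fB$. This proves \eqref{eq:L2} when every $w_p$ is $\delta_p$.

\emph{Step 4: cancellation of the theta term.}
For $p\mid\ell$, let $\Pi_p$ denote averaging over the $P+1$ cosets of $\Gamma_0(L)$ in $\Gamma_0(L/p)$. It is an orthogonal projection, and $\Pi_pE_{L'}=E_{L'/p}/(P+1)$ whenever $p\mid L'\mid L$. Thus $E_w$ is obtained from $E_L$ by applying $1-\Pi_p$ for each $p$ with $w_p=\delta_p^\circ$. Fix one such $p$. Unfolding as before,
\begin{equation}\label{eq:unfold2}
\|E_w\|^2\leq\big\langle(1-\Pi_p)E_L,E_L\big\rangle=O(R^2)+\sum_{c\neq0}\one_{\frac Lp\mid c}\,\delta_p^\circ(c)\frac{g(0,c)}{|c|}\Psi(c).
\end{equation}

Write $c=\eta j^r$, with $\eta$ in a set of representatives for $\cO^\times/\cO^{\times r}$. Each $c$ arises $r$ times. For $x\in K_S^\times$ we have $\omega_{cx^r}=\operatorname{diag}(x^{-r},x^r)\omega_c$. Left multiplication by this diagonal matrix scales the bottom row by $x^r$ and introduces no cocycle. It follows that $x\mapsto\Psi(\eta x^r)$ has multiplicative derivatives $O(R^2)$, and is invariant under a fixed open subgroup at the finite places.

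Partition $K_S^\times$ smoothly into translates of a fixed compact set. Only $O((2+R)^\ep)$ pieces meet the range of $j$. So the last sum in \eqref{eq:unfold2} is a combination of that many sums
\[
\sum_{j\in\cO}\one_{\frac Lp\mid j}\,\delta_p^\circ(j)\frac{\varphi(j)}{|j|}W\Big(\frac jx\Big),
\]
with $W$ admissible, $\|W\|\ll R^2$, and $1\ll|x|\ll R^{2/r}$.

Insert $\varphi(j)/|j|=\sum_{(d)\mid(j)}\mu(d)/|d|$, where necessarily $|d|\ll|x|$. Count the multiples of each modulus by Lemma~\ref{lem:PV} with $c=1$, and then complete the sum over $(d)$. The total error is $O(R^2\log(2+R))$. The main term is $|x|\int W$ times an Euler product, whose factor at $p$ is
\[
\frac1P\Big(1-\frac1P\Big)-\frac1{P+1}\Big(1-\frac1{P^2}\Big)=0.
\]
This proves \eqref{eq:L2} with $u=0$. The proposition follows from \eqref{eq:toL2}.
\end{proof}

\section{Second moment asymptotics}\label{sec:second}

In this section we prove Proposition~\ref{prop:second}.

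\subsection{The approximate functional equation}

Write $t:=1/(P+1)$, and define the even function
\[
\alpha_p(s):=ty^{-1}+(1-t)y=\frac{\sqrt P}{P+1}\big(P^s+P^{-s}\big).
\]
The Dirichlet polynomial
\[
\mathcal P(s,q):=|\nu_q(b)|^2\prod_{p\mid a_1}\big(\nu_q(p)+\alpha_p(0)-\alpha_p(s)\big)\prod_{p\mid a_2}\big(\overline{\nu_q(p)}+\alpha_p(0)-\alpha_p(s)\big)
\]
is even in $s$, and equals $\nu_q(m_1)\overline{\nu_q(m_2)}$ at $s=0$. By Lemma~\ref{lem:Z},
\begin{equation}\label{eq:afe2}
A(q)\nu_q(m_1)\overline{\nu_q(m_2)}=\frac2{2\pi i}\int_{(2)}|q|^sG(s)\widetilde G(s)Z(s,q)\mathcal P(s,q)\frac{ds}s.
\end{equation}

Fix $p$ and abbreviate $\nu=\nu_q(p)$, $\delta=\delta_p$, and $\delta^\circ=\delta_p^\circ$. Let $R_p[w_1,w_2]$ be the series in \eqref{eq:Rp} with the extra weight $w_1(p^i)w_2(p^j)$. Lemma~\ref{lem:rho} gives, for every $q$,
\[
R_p[\delta,1-\delta]=\sum_{j\geq1}(\nu y)^j\qquad\text{and}\qquad R_p[1-\delta,1]=1+\sum_{j\geq1}(\bar\nu y)^j.
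\]
It also gives $R_p[\delta,\delta]=0$ if $p\nmid q$. Checking the cases $p\nmid q$ and $p\mid q$ separately, we obtain
\begin{align}
|\nu|^2R_p&=R_p-R_p[\delta,\delta]-\one_{p\mid q},\label{eq:loc1}\\
\nu R_p&=y^{-1}R_p[\delta,1-\delta]+yR_p[1-\delta,1]-y\one_{p\mid q}.\label{eq:loc2}
\end{align}
Subtracting $\alpha_p(s)R_p$ from \eqref{eq:loc2} yields
\begin{equation}\label{eq:loc3}
\big(\nu+\alpha_p(0)-\alpha_p(s)\big)R_p=(y^{-1}-y)R_p[\delta^\circ,1]-y^{-1}R_p[\delta,\delta]-y\one_{p\mid q}+\alpha_p(0)R_p.
\end{equation}
The same identities hold for $\bar\nu$ with the two weights interchanged.

Multiplying out, $\mathcal P(s,q)\prod_pR_p(s,q)$ becomes a sum of $O(X^\ep)$ terms
\begin{equation}\label{eq:term}
\pm YB^s\,\one_{e\mid q}\sum_{\substack{(c_1),(c_2)\\(c_1c_2,e)=1}}w_1(c_1)w_2(c_2)\frac{\psi((c_1))\overline{\psi((c_2))}}{|c_1c_2|^{1/2+s}}\cdot\frac{\rho(q;c_1,c_2)}{\sigma(c_1,c_2)}.
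\end{equation}
Here $Y,B>0$, and $e$ is a balanced generator of the product of the primes at which $\one_{p\mid q}$ was chosen. Each $w_i$ is a product of factors $\delta_p$ or $\delta_p^\circ$ over the primes dividing some squarefree $\ell_i$ coprime to $e$.

We apply Poisson summation in $q$ to each term. Let $\Phi_s(x):=\Phi(x)|x|^s$. By \eqref{eq:rhoFT} and \eqref{eq:rhoe}, for $(c_1c_2,e)=1$ we have
\begin{equation}\label{eq:poisson}
\cS\big(|q|^s\one_{e\mid q}\rho(q;c_1,c_2)\big)=\frac{X^{1+s}}{|ec_1c_2|}\sum_{k\in\cO}\leg e{c_1}g(k,c_1)\overline{\leg e{c_2}g(k,c_2)}\;\widehat{\Phi_s}\Big(\frac{k[X]}{ec_1c_2}\Big).
\end{equation}
On the right side the residue symbols enforce the coprimality condition.

\subsection{The main term}

The frequency $k=0$ replaces each periodic function of $q$ by its mean $\langle\cdot\rangle$, and means factor over primes. Suppose that $\Re s\geq-\frac1{20}$. Lemma~\ref{lem:rho}, \eqref{eq:loc1}, and \eqref{eq:loc2} give, with absolute implied constants,
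\begin{equation}\label{eq:means}
\begin{gathered}
\langle R_p\rangle=1+O(|y|^3),\qquad\langle|\nu|^2R_p\rangle=1-P^{-1}+O(|y|^3),\\
\langle\nu R_p\rangle,\ \langle\bar\nu R_p\rangle=y(1-P^{-1})+O(|y|^2).
\end{gathered}
\end{equation}
Since $|y|\leq P^{-9/20}$, the Euler product of the means converges absolutely.

Move the contour to $\Re s=-\frac1{20}$. On that line the factor at each $p\mid a_1a_2$ is $O(P^{-9/20})$, so the new integral is $O(X^{19/20+\ep}|a_1a_2|^{-9/20})$. We cross a pole of order at most two at $s=0$. Since $\alpha_p(0)-\alpha_p(s)$ vanishes to second order there, it does not affect the residue. The residue is therefore $X\Res_{s=0}X^s\mathcal G_{m_1,m_2}(s)$, where
\begin{equation}\label{eq:G}
\mathcal G_{m_1,m_2}(s):=\frac2s\,G(s)\widetilde G(s)\check\Phi(s)\zeta(1+2s)\prod_p\big\langle\nu^{v_p(m_1)}\bar\nu^{v_p(m_2)}R_p\big\rangle.
\end{equation}

\subsection{The error term}

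Choose an admissible $V_0$ whose translates by $\cO^\times$ and by the powers of $[2]$ sum to $1$. This turns the sums over ideals in \eqref{eq:term} into sums over elements $c_i$, weighted by $V_0(c_i/[C_i])$ with $C_i\gg1$ dyadic. We estimate the terms with $k\neq0$ in one such block. By symmetry we may assume $C_1\geq C_2$.

In this block we expand two kinds of local terms further. At $p\mid a_1$ we use
\[
R_p[\delta,\delta]=R_p[\delta^\circ,\delta]+tR_p[1,\delta],
\]
and at $p\mid a_2$ we use $R_p[1,\delta^\circ]=R_p[1,\delta]-tR_p$. Every term still has the form \eqref{eq:term}. But now $w_2(c)=\one_{\ell_2\mid c}$, so that $C_2\gg|\ell_2|$.

If $C_1C_2>X^{1+\ep}B$, moving $s$ far to the right shows that the block is negligible. Otherwise we move to $\Re s=\ep$. The decay of $\widehat{\Phi_s}$ lets us restrict to
\[
k\in[N]\fB,\qquad N:=X^{\ep-1}|e|C_1C_2.
\]
Since $k\neq0$, we may assume that $1\ll N\leq X^{2\ep}|e|B$.

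Next we separate variables. We have $\psi((c))=\overline{\psi_S(c)}$, where $\psi_S$ is the component of $\psi$ on $K_S^\times$, and $\sigma$ is locally constant. So, after extracting the powers of $X$, $C_1$, and $C_2$, the smooth factors in \eqref{eq:term} and \eqref{eq:poisson} form an admissible function of $(c_1/[C_1],c_2/[C_2])$. Its derivatives are bounded polynomially in $s$, uniformly in $k$. Fourier expansion writes it as a sum of products of admissible functions, with coefficients that decay rapidly, uniformly in $k$. The dependence on $s$ is absorbed by $G\widetilde G$.

By Cauchy--Schwarz and Proposition~\ref{prop:key}, the block contributes
\[
\ll X^\ep\,\frac{YX}{|e|(C_1C_2)^{1/2}}\prod_{i=1}^2\Big(|e|+\frac N{|\ell_i|}\Big)^{1/2}(1+u_i)^{1/2}.
\]
We have
\[
\frac1{|e|N}\prod_{i=1}^2\Big(|e|+\frac N{|\ell_i|}\Big)=\frac{|e|}N+\frac1{|\ell_1|}+\frac1{|\ell_2|}+\frac N{|e\ell_1\ell_2|}\ll X^\ep|e|\max\Big(1,\frac B{|\ell_1\ell_2|}\Big).
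\]
So the contribution is
\begin{equation}\label{eq:block}
\ll X^{1/2+\ep}\,Y_0\,(1+u_1)^{1/2}(1+u_2)^{1/2},\qquad Y_0:=Y|e|^{1/2}\max\Big(1,\frac B{|\ell_1\ell_2|}\Big)^{1/2}.
\end{equation}

The two values of $R^2$ in Proposition~\ref{prop:key} are at most $XC_1/C_2$ and $XC_2/C_1$. Moreover $1\leq C_1/C_2\ll X^{1+\ep}B/|\ell_2|^2$. Therefore
\[
u_1\ll\frac{X^{2/r+\ep}}{|\ell_1e|}\Big(\frac B{|\ell_2|^2}\Big)^{1/r},\qquad u_2\leq\frac{X^{1/r}}{|\ell_2e|},\qquad u_1u_2\leq\frac{X^{2/r}}{|\ell_1\ell_2e^2|}.
\]
Recall that $u_1=0$ if $w_1$ has a factor $\delta_p^\circ$. Hence \eqref{eq:block} is
\begin{equation}\label{eq:block2}
\ll X^\ep\big(X^{\frac12}Y_0+X^{\frac12+\frac1{2r}}Y_2+X^{\frac12+\frac1r}(Y_1+Y_3)\big),
\end{equation}
where
\[
Y_1:=\frac{Y_0}{|\ell_1e|^{1/2}}\Big(\frac B{|\ell_2|^2}\Big)^{\frac1{2r}},\qquad Y_2:=\frac{Y_0}{|\ell_2e|^{1/2}},\qquad Y_3:=\frac{Y_0}{|\ell_1\ell_2e^2|^{1/2}},
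\]
except that $Y_1=Y_3=0$ if $w_1$ has a factor $\delta_p^\circ$.

\subsection{Endgame for the error term}

Each $Y_j$ is at most the product of the corresponding local quantities over $p\mid m_1m_2$. The table lists every local term coming from \eqref{eq:loc1} and \eqref{eq:loc3}. Its numerical entries are upper bounds, up to absolute constants.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|cc|ccc}
\text{prime}&\text{local term}&Y&B&Y_0&Y_2&Y_1,\ Y_3\\ \hline
p\mid a_1&[\delta^\circ,1]\text{ or }[\delta^\circ,\delta]&P^{1/2}&P&P^{1/2}&P^{1/2}&0\\
&[1,\delta]&P^{-1/2}&P&P^{-1/2}&1&P^{-1/2}\\ \hline
p\mid a_2&[1,\delta]\text{ or }[\delta,\delta]&P^{1/2}&P&P^{1/2}&1&P^{\frac12-\frac1{2r}}\\
&[1,1]&P^{-1/2}&P&1&1&P^{\frac1{2r}}\\ \hline
p\mid a_1a_2&\alpha_p(0)R_p&P^{-1/2}&1&P^{-1/2}&1&P^{-1/2}\\
&\one_{p\mid q}&P^{-1/2}&P^{-1}&1&1&P^{-1/2}\\ \hline
p\mid b&[1,1]\text{ or }[\delta,\delta]&1&1&1&1&1\\
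&\one_{p\mid q}&1&1&P^{1/2}&1&1
\end{array}
\]
It follows that
\[
Y_0\ll X^\ep|m_1m_2|^{\frac12},\qquad Y_2\ll X^\ep|a_1|^{\frac12},\qquad Y_1+Y_3\ll X^\ep|a_1|^{-\frac12}|a_2|^{\frac12-\frac1{2r}}.
\]
Thus \eqref{eq:block2} is $O(X^\ep\cR(m_1,m_2))$. The blocks with $C_2>C_1$ give $O(X^\ep\cR(m_2,m_1))$ in the same way. This proves Proposition~\ref{prop:second}. \qed

\section{First moment asymptotics}\label{sec:first}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Lemma~\ref{lem:FE} gives the unbalanced approximate functional equation
\begin{align*}
L_q(\tfrac12)&=\frac1{2\pi i}\int_{(2)}G(s)\big(|q|^{\frac12}X^{\frac14}\big)^sL_q(\tfrac12+s)\frac{ds}s\\
&\quad+\frac{\epsilon_0\overline{\nu_S(q)}}{|q|^{1/2}}\cdot\frac1{2\pi i}\int_{(2)}\widetilde G(s)\big(|q|^{\frac12}X^{-\frac14}\big)^sD_q(\tfrac12+s)\frac{ds}s.
\end{align*}

\emph{The main sum.} Multiply the first integral by $\nu_q(m)$, expand $L_q$ as a sum over $(n)$, and sum over $q$ using Lemma~\ref{lem:PV} with $c=mn$. In the error term, the ideals with $|n|>X^{3/4+\ep}$ are negligible. The others contribute $O(X^{3/4+\ep}|m|^{1/2})$, as we see on the line $\Re s=\ep$. The main term is
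\[
\frac X{2\pi i}\int_{(2)}G(s)X^{3s/4}\check\Phi\Big(\frac s2\Big)\sum_{(n)=(m^{r-1}j^r)}\frac{\psi((mn))}{|n|^{1/2+s}}\frac{\varphi(mn)}{|mn|}\frac{ds}s.
\]
Since $r\geq3$, the series converges absolutely for $\Re s\geq-\frac18$. Moving to that line gives the stated main term, with error $O(X^{29/32}|m|^{-3/4})$.

\emph{The dual sum.} Up to a negligible error we may truncate $D_q$ to $|k|\leq N:=X^{1/4+\ep}$ and move to $\Re s=\ep$. Choose balanced generators $k$ and $m$. By \eqref{eq:recip}, it suffices to bound
\[
X^{\ep-1/2}\sum_{\substack{(k)\\|k|\leq N}}\frac1{|k|^{1/2}}\Big|\sum_q\leg mq g(k,q)V\Big(\frac q{[X]}\Big)\Big|,\qquad V(x):=\Phi(x)\overline{\nu_S(x)}|x|^{\frac{s-1}2}.
\]
Apply Cauchy--Schwarz and Proposition~\ref{prop:key} with $\ell=1$, $e=m$, and $C=X$. Here $|m|\leq N$, so $R\leq X$. We obtain the bound
\[
\ll X^{5/8+\ep}\big(1+X^{1/r}|m|^{-1/2}\big).
\]
This is acceptable because $\frac58+\frac1r\leq\frac{23}{24}$.
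\end{proof}

\section{Choosing the mollifier}\label{sec:mollifier}

Put $\theta_3:=\frac15$ and $\theta_r:=\frac14$ for $r\geq4$. Fix $0<\theta<\theta_r$ and a smooth real function $H$ with compact support in $(-1,\theta)$ and $H(0)=1$. Let $M:=X^\theta$ and
\[
\cM(q):=\sum_{(m)}\mu(m)H\Big(\frac{\log|m|}{\log X}\Big)\frac{\nu_q(m)}{|m|^{1/2}}.
\]

\subsection{The first mollified moment}

The error terms in Proposition~\ref{prop:first} contribute
\[
\ll X^{3/4+\ep}M+X^{23/24+\ep}=o(X).
\]
Grouping the main terms according to $(c)=(mn)$, we get
\[
X\check\Phi(0)\sum_{(c)\text{ an $r$-th power}}\frac{\psi((c))\varphi(c)}{|c|^{3/2}}\sum_{(m)\mid(c)}\mu(m)H\Big(\frac{\log|m|}{\log X}\Big).
\]
As $X\to\infty$, the inner sum tends to $\one_{(c)=(1)}$. By dominated convergence,
\begin{equation}\label{eq:M1}
\cS\big(L_q(\tfrac12)\cM(q)\big)=\big(\check\Phi(0)+o(1)\big)X.
\end{equation}

\subsection{The second mollified moment}

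Weighted by $|m_1m_2|^{-1/2}$, the error terms in Proposition~\ref{prop:second} sum to
\[
\ll X^\ep\Big(X^{\frac12}M^2+X^{\frac12+\frac1{2r}}M^{\frac32}+X^{\frac12+\frac1r}M^{1-\frac1{2r}}+X^{\frac{19}{20}}M^{\frac1{10}}\Big).
\]
This is $o(X)$, because
\[
\theta<\theta_r=\min\Big(\frac14,\ \frac{r-1}{3r},\ \frac{r-2}{2r-1}\Big).
\]

We evaluate the main term by the usual Fourier method for smooth sieve weights, as in \cite{Poly}. Write $H(x)=\int_\R h(t)e^{-(1+it)x}\,dt$ with $h$ a Schwartz function, and put $z_j:=(1+it_j)/\log X$. Compute the residue on the circle $|s|=1/(2\log X)$, where the sums over $m_1$ and $m_2$ converge absolutely. By \eqref{eq:means},
\[
\sum_{(m_1),(m_2)}\frac{\mu(m_1)\mu(m_2)}{|m_1|^{\frac12+z_1}|m_2|^{\frac12+z_2}}\prod_p\big\langle\nu^{v_p(m_1)}\bar\nu^{v_p(m_2)}R_p\big\rangle=\frac{\zeta(1+z_1+z_2)\,\mathcal A(s,z_1,z_2)}{\zeta(1+s+z_1)\zeta(1+s+z_2)}.
\]
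Here $\mathcal A$ is holomorphic when all three real parts exceed $-\frac1{20}$, and its Euler factors are $1+O(P^{-4/3})$ with an absolute constant. In particular $\mathcal A_S:=\mathcal A(0,0,0)$ tends to $1$ as $S$ exhausts the places of $K$.

The range $\max|t_j|>\sqrt{\log X}$ contributes $o(X)$, by the decay of $h$. In the remaining range $z_1,z_2\to0$, and we may replace each zeta function by its polar part, at a total cost $o(X)$. The residues of $\zeta$ cancel, and
\[
\Res_{s=0}\frac{X^s}{s^2}\cdot\frac{(s+z_1)(s+z_2)}{z_1+z_2}=1+\frac{(1+it_1)(1+it_2)}{2+it_1+it_2}.
\]
Integrating against $h(t_1)h(t_2)$ gives
\begin{equation}\label{eq:M2}
\cS\big(A(q)|\cM(q)|^2\big)=\mathcal A_S\check\Phi(0)\Big(1+\int_0^\infty H'(x)^2\,dx\Big)X+o(X).
\end{equation}

\subsection{Final density computation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Cauchy--Schwarz, together with \eqref{eq:A}, \eqref{eq:M1}, and \eqref{eq:M2}. Let $H$ approach $1-x/\theta$ on $[0,\theta]$, so that $\int_0^\infty H'^2\to1/\theta$, and then let $\theta\to\theta_r$. We obtain
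\begin{equation}\label{eq:CS}
\liminf_{X\to\infty}\frac1X\,\cS\big(\one_{L(1/2,\psi\chi_q)\neq0}\big)\geq\frac{\check\Phi(0)}{\mathcal A_S}\cdot\frac{\theta_r}{1+\theta_r}.
\end{equation}

Take $X=T^{[K:\Q]}$. Let $\mathcal F_S(T)$ be the set of $q\in\cO_K\cap T\Omega$ with $q\equiv a\bmod\mathfrak m$ that have valuation at most $1$ at every finite place of $S$. It consists of the $q\in\cO$ with $q/[X]\in\Omega\times\Omega_S$, for a compact open subset $\Omega_S$ of the finite part of $K_S^\times$. Hence $\#\mathcal F_S(T)\sim\mathcal V_SX$, where $\mathcal V_S$ is the volume of $\Omega\times\Omega_S$. The class of $a$ contains a squarefree element, so $\mathcal V_S$ is bounded below independently of $S$.

At each finite place of $S$ not dividing $r\mathfrak m$, a coset of the $r$-th powers fills at most $1/r$ of the local factor of $\Omega_S$. So the exceptional coset accounts for a fraction of $\mathcal V_S$ that tends to $0$ as $S$ grows. In each of the finitely many other cosets, approximate the indicator function of $\Omega\times\Omega_S$ from below by functions $\Phi$, and apply \eqref{eq:CS}. Given $\ep>0$, we conclude that if $S$ and then $T$ are large enough, then $L(1/2,\psi\chi_q)\neq0$ for at least
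\[
\Big(\frac{\theta_r}{1+\theta_r}-\ep\Big)\#\mathcal F_S(T)
\]
elements $q$ of $\mathcal F_S(T)$.

Finally, $\mathcal F(T)\subset\mathcal F_S(T)$. Every element of the difference is a non-zero element of $\cO_K\cap T\Omega$ divisible by the square of a prime outside $S$. There are $O\big(X\sum_{\mathfrak p\notin S}N(\mathfrak p)^{-2}\big)$ of these, with a constant depending only on $K$ and $\Omega$. This is less than $\ep\,\#\mathcal F_S(T)$ when $S$ is large. Since $\theta_r/(1+\theta_r)$ equals $\frac16$ for $r=3$ and $\frac15$ for $r\geq4$, the theorem follows.
\end{proof}

\end{document}
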